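\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\kB}{\mathcal B}
\newcommand{\kE}{\mathcal E}
\newcommand{\kG}{\mathcal G}
\newcommand{\kI}{\mathcal I}
\newcommand{\kL}{\mathcal L}
\newcommand{\kN}{\mathcal N}
\newcommand{\kO}{\mathcal O}
\newcommand{\kU}{\mathcal U}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title{Long-time error analysis of variational integrators of nonlinear wave equations}
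\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulations of nonlinear wave equations in two or more space dimensions are shown to have the correct statistics for times that are a negative power of the time step. The initial data are Gaussian about an arbitrary smooth state, and no smallness, hyperbolicity, mixing or genericity is assumed. With high probability the numerical solution is shadowed by an exact one, and the shadowing solutions have nearly the correct distribution. They are found by adjusting high frequency waves in the data, whose resonant interactions steer the unstable modes.
\end{abstract}

\section{Introduction}

Let $\TT^d=(\RR/2\pi\ZZ)^d$, $d\ge2$. The Lagrangian
\[
 L=\int_{\TT^d}\Bigl(\tfrac12u_t^2-\tfrac12|\nabla u|^2-\tfrac12u^2-V(u)\Bigr)\,dx
\]
has, with $f=V'$, the Euler--Lagrange equation
\begin{equation}\label{eq:wave}
 u_{tt}-\Delta u+u+f(u)=0.
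\end{equation}
We assume that $f$ is smooth and that, for some $n_0\ge3$,
\begin{equation}\label{eq:f}
 |f^{(j)}(u)|\le C_j(1+|u|)^{C_j}\quad(j\ge0),\qquad
 \inf_{u\in\RR}\sum_{n=3}^{n_0}|f^{(n)}(u)|>0.
\end{equation}
This includes the sine-Gordon equation and every polynomial nonlinearity of degree at least three.

Variational integrators~\cite{MPS,MW} are derived from a discrete form of Hamilton's principle. For finite dimensional systems, Patrick and Cuell~\cite{PC} proved that a discrete Lagrangian of order~$r$ gives a local error $O(h^{r+1})$. The error at time~$T$ is then $O(h^re^{CT})$, which says nothing once $T$ exceeds a multiple of $\log(1/h)$. But these integrators are meant for much longer runs. In such runs one does not expect the individual trajectory to be accurate. One expects the \emph{statistics} of the trajectories to be accurate, and one wants to know whether they are.

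Backward error analysis~\cite{HLW} explains the behavior of conserved quantities, but does not by itself control time correlations or exit times. Reich~\cite{Reich} obtained accurate long-time averages under hyperbolicity assumptions, which mechanical systems of practical interest are rarely known to satisfy. Without uniform hyperbolicity, shadowing has been verified for particular computed orbits~\cite{HYG}, but a shadowing orbit can be statistically atypical~\cite{CW}. Tupper~\cite{Tupper1,Tupper2} formulated the needed property, which he called \emph{weak shadowing}: most numerical trajectories should be close to exact ones, and those exact ones should have nearly the right distribution. He conjectured accuracy in distribution for a model of molecular dynamics, and showed that it is equivalent to weak shadowing. For~\eqref{eq:wave} on a torus, the long-time numerical results known to us concern small data or weak nonlinearity; see for example~\cite{BFS,BFY,CHL}.

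We prove weak shadowing for~\eqref{eq:wave}, with constants that are polynomial in~$T$ (Theorem~\ref{thm:main}). The initial state is an arbitrary smooth state plus a Gaussian field of amplitude~$\eps$, with a power law spectrum. The field may have any prescribed finite number of derivatives. For the sine-Gordon and defocusing cubic equations in dimensions two and three, and for an integrator of order~$r$, it follows (Theorem~\ref{thm:order}) that
\begin{equation}\label{eq:intro}
 \bigl|\EE\,\kO(\text{numerical})-\EE\,\kO(\text{exact})\bigr|
 \le C\,h^r\Bigl(T+\frac1\eps+\log\frac1h\Bigr)^A
\end{equation}
for every bounded Lipschitz function $\kO$ of the \emph{whole trajectory} on $[0,T]$. Thus the statistics are correct up to times $h^{-c}$, even when the randomness has amplitude only~$h^c$. The ordinary leapfrog scheme, at a fixed Courant number, is included. We also obtain a shadowing lemma for arbitrary small forcings, valid for almost every initial state (Theorem~\ref{thm:shadow}). To our knowledge these are the first results of this kind for large solutions of a specified, deterministic, nonintegrable Hamiltonian field theory.

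The proof combines several known ideas. The reduction to finitely many low modes follows Foias and Prodi~\cite{FP}, in the form of multiple shooting. Controlling those modes by a lower bound on a Malliavin matrix is familiar for equations driven by noise~\cite{EH,HM}. Here there is no noise, and the only available controls are in the initial data. Interacting waves were used as artificial sources by Kurylev, Lassas and Uhlmann~\cite{KLU} in inverse problems. We pass from a large mixed derivative to a small probability by the box argument of Carbery, Christ and Wright~\cite{CCW}. The new point is that the high frequencies of typical data control all the low modes, at all times in $[0,T]$, at a polynomial cost (Theorem~\ref{thm:control}).

The exponent $A$ is large and we do not compute it. The argument does not apply when $d=1$, and it does not settle Tupper's conjecture for particles. From the integrator we use only its local order and its linear stability.

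\section{Preview by example}

This section describes the argument for $f(u)=u^3$ and $d=2$. The proofs are in Sections~\ref{sec:pinned}--\ref{sec:examples}.

\subsection{The integrator}

On a grid of spacing $\ell$, with forward differences $\nabla_\ell$, take the discrete action
\[
 h\ell^d\sum_{j,x}\Bigl(\frac{(u^{j+1}-u^j)^2}{2h^2}
 -\frac12|\nabla_\ell u^j|^2-\frac12(u^j)^2-V(u^j)\Bigr).
\]
Its critical points satisfy the leapfrog scheme
\begin{equation}\label{eq:leapfrog}
 \frac{u^{j+1}-2u^j+u^{j-1}}{h^2}-\Delta_\ell u^j+u^j+f(u^j)=0.
\end{equation}
We start it in the usual velocity Verlet way, from the grid values of $u(0)$ and $u_t(0)$.

\subsection{Pinning}

Errors can grow exponentially, but the nonlinearity changes a wave of frequency~$k$ only at the relative rate $1/|k|$. Suppose that the low modes are reset, at closely spaced times, to prescribed values~$y$. The resulting \emph{pinned} evolution is stable, and its numerical error is $h^2$ times a polynomial in~$T$.

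The resets introduce jumps, which form a vector $F(y,z_0)$, where $z_0$ is the initial state. A pinned solution is a true solution exactly when $F=0$. If $y$ is read from a numerical solution, then $F$ is small. To shadow that solution, we must remove the jumps by changing~$z_0$.

\subsection{Steering}

Add to $z_0$ three small free waves, with wave vectors
\[
 k_1=(a_1,\beta),\qquad k_2=(a_2,-\beta),\qquad k_3=(a_1+a_2,0)-\xi,
\]
where $a_1,a_2$ are very large. The waves stay almost free on $[0,T]$. Through the cubic term they exert a force proportional to $e^{\ii(\xi\cdot x-\tau t)}$, where
\[
 \tau\approx|k_1|+|k_2|-|k_3|\approx\xi_1+\frac{\beta^2}{2a_1}+\frac{\beta^2}{2a_2}.
\]
By choosing $\beta$, and conjugating if necessary, we reach any $(\tau,\xi)$. So any slowly varying force can be synthesized from the initial data. Two waves would not suffice, because they reach only $|\tau|\lesssim|\xi|$.

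This concerns a third derivative of $F$, whereas the implicit function theorem needs the first. Randomness makes up the difference, since two of the three waves are already present in typical data.

\subsection{Distribution}

The correction of $z_0$ depends on $y$, and $y$ may depend on $z_0$ with exponential sensitivity. That sensitivity could spoil the distribution of the shadowing solutions. However, the jump at a given time involves only the current and earlier entries of~$y$. Because of this triangular structure, the Jacobian determinant of the correction can be computed \emph{with $y$ held fixed}, and so it is close to one.

\section{Pinned solutions}\label{sec:pinned}

Give $\TT^d$ its normalized measure. Let $\omega=(1-\Delta)^{1/2}$, with symbol $\omega_k=(1+|k|^2)^{1/2}$. We use the state $z=(u,v)$, where $v=\omega^{-1}u_t$, in the spaces $X^j=H^j\times H^j$ with norms $\|z\|_j$. Equation~\eqref{eq:wave} becomes
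\begin{equation}\label{eq:system}
 \dot z=J\omega z+\kN(z),\qquad J(u,v)=(v,-u),\qquad
 \kN(z)=\bigl(0,-\omega^{-1}f(u)\bigr).
\end{equation}
Solutions are understood in the sense of Duhamel's formula. The free flow $U(t)=e^{tJ\omega}$ rotates each pair $(\hat u_k,\hat v_k)$ through the angle $\omega_kt$. Equivalently, it multiplies $u+\ii v$ by $e^{-\ii\omega t}$.

Fix integers $s_0>d/2$ and $s\ge s_0+1$. For integers $j>d/2$, the maps $u\mapsto f^{(i)}(u)$ are smooth on $H^j$. By~\eqref{eq:f} and the standard product and composition estimates, each of their derivatives is bounded by a polynomial in $\|u\|_{H^j}$.

\begin{definition}\label{def:disc}
A \emph{discretization of order $r\ge1$} consists of linear maps $\iota_h\colon X^s\to X^{s_0}$ and maps $\Phi_h=U_h+hN_h$ of $X^{s_0}$ to itself, for $h$ in a subset of $(0,1]$, such that the following hold uniformly in~$h$.
\begin{enumerate}
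\item $U_h$ is linear, has norm at most $1$, and commutes with the Fourier projections onto balls $|k|\le\kappa$.
\item $N_h\colon X^{s_0}\to X^{s_0+1}$ is $C^2$, and its first two derivatives at $z$ are bounded by $C(1+\|z\|_{s_0})^C$.
\item $\|\iota_hz-z\|_{s_0}\le Ch^r\|z\|_s$. If $z(t)$ solves~\eqref{eq:system} on $[0,h]$ with $\|z(t)\|_s\le B$, where $B\ge1$, and $\zeta(t)$ solves the linearized equation along it, then
\begin{align*}
 \|\Phi_h(z(0))-z(h)\|_{s_0}&\le CB^Ch^{r+1},\\
 \|D\Phi_h(z(0))\zeta(0)-\zeta(h)\|_{s_0}&\le CB^Ch^{r+1}\sup\nolimits_t\|\zeta(t)\|_s.
\end{align*}
\end{enumerate}
The \emph{numerical solution} from $z_0$ is $z^h_j=\Phi_h^j(\iota_hz_0)$.
\end{definition}

Proposition~\ref{prp:schemes} verifies these conditions for~\eqref{eq:leapfrog}, and for methods of arbitrary order.

\begin{definition}\label{def:mu}
Fix $p>s+d/2$. Given $z_*=(u_*,v_*)\in X^s$ and $0<\eps\le1$, the \emph{ensemble} $\mu$ is the law on $X^s$ of $z_0=(u_0,v_0)$, where
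\[
 u_0+\ii v_0=u_*+\ii v_*+\sum_{k\in\ZZ^d}\sigma_kg_ke^{\ii k\cdot x},\qquad
 \sigma_k=\eps\omega_k^{-p},
\]
and all the $\Re g_k$ and $\Im g_k$ are independent standard Gaussians.
\end{definition}

All large quantities are measured by one parameter $\Lambda$, which is assumed to be sufficiently large and to satisfy
\begin{equation}\label{eq:range}
 1\le T\le\Lambda,\qquad \eps\ge1/\Lambda.
\end{equation}
The letter $C$ denotes constants that may change from line to line. These constants, and the lower threshold for $\Lambda$, depend only on $d,f,s_0,s,p$ and the constants of Definition~\ref{def:disc}.

We also need two Fourier norms, for complex valued functions or pairs of functions:
\[
 [w]=\sum_l|\hat w_l|,\qquad [w]_k=\sum_l\omega_{l-k}|\hat w_l|\quad(k\in\ZZ^d).
\]
Here $|\cdot|$ is the Euclidean norm, so $U(t)$ is an isometry for both. The second norm measures concentration near the frequency~$k$. From $\omega_{k+l}\le2\omega_k\omega_l$ and $s>d/2+1$, we have
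\begin{equation}\label{eq:norms}
\begin{gathered}
 {[ww']}\le[w][w'],\qquad [ww']_{k+k'}\le2[w]_k[w']_{k'},\\
 [w]\le[w]_k,\qquad[\omega^{-1}w]\le\frac2{\omega_k}[w]_k,\qquad [w]_0\le C\|w\|_{H^s}.
\end{gathered}
\end{equation}

Choose $b=\Lambda^C$ with two properties. First, if $\|u\|_{H^s}\le5\Lambda$, then multiplication by $f'(u)$ has norm at most $b$ for each of $L^2$, $H^s$, $[\,\cdot\,]$ and $[\,\cdot\,]_k$. Second, $DN_h(z)\colon X^{s_0}\to X^{s_0+1}$ has norm at most $b$ if $\|z\|_{s_0}\le5\Lambda$.

Let $P$ be the projection onto the frequencies $|k|\le\kappa=4bT$, and let $Q=1-P$. Choose \emph{nodes}
\[
 0=t_0<t_1<\dots<t_{\bar m}=T,\qquad \frac1{16b}\le t_m-t_{m-1}\le\frac1{4b}.
\]
Let $Y=(PX^0)^{\bar m}$, with its Euclidean norm. Its dimension $M$ is at most $\Lambda^C$. On $PX^0$, the norms $[\,\cdot\,]$ and $\|\cdot\|_j$, $0\le j\le s$, are equivalent up to factors $\Lambda^C$.

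\begin{definition}\label{def:pinned}
The \emph{pinned solution} of $(y,z_0)\in Y\times X^s$ has $z(0)=z_0$, solves~\eqref{eq:system} on each interval $[t_{m-1},t_m)$, and is reset by
\[
 z(t_m)=y_m+Qz(t_m-),\qquad 1\le m\le\bar m.
\]
It is \emph{bounded by $B$} if it exists on $[0,T]$ and $\sup_t\|z(t)\|_s\le B$. Its \emph{mismatch} $F(y,z_0)\in Y$ has the components
\[
 F_m(y,z_0)=Pz(t_m-)-y_m.
\]
If the nodes are multiples of $h$, then the \emph{numerical pinned solution} and its mismatch $F^h$ are defined in the same way, by starting at $\iota_hz_0$ and iterating $\Phi_h$ between resets.
\end{definition}

\begin{remark}\label{rem:triangular}
The mismatch vanishes exactly when the resets have no effect. Also, $F_m+y_m$ depends only on $z_0$ and $y_1,\dots,y_{m-1}$. Hence $\det\partial_yF=(-1)^M$, and $z_0$ determines at most one $y$ with $F(y,z_0)=0$. The same is true of~$F^h$.\qed
\end{remark}

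The purpose of pinning is the following estimate, which has no exponential factor.

\begin{lemma}\label{lem:linear}
Let $\|\cdot\|$ be one of $\|\cdot\|_0$, $\|\cdot\|_s$, $[\,\cdot\,]$, $[\,\cdot\,]_k$, and suppose that multiplication by $q(t)$ has norm at most~$b$. Suppose that $\zeta$, with first component $w$, satisfies
\begin{equation}\label{eq:linear}
 \dot\zeta=J\omega\zeta-\bigl(0,\omega^{-1}(qw)\bigr)+\rho,\qquad
 \zeta(t_m)=y'_m+Q\zeta(t_m-),
\end{equation}
where $y'_m=Py'_m$. Then
\[
 \sup_t\|\zeta(t)\|\le4\Bigl(\|\zeta(0)\|+\max_m\|y_m'\|+\int_0^T\|\rho\|\,dt\Bigr).
\]
The same holds on any initial part of $[0,T]$.
\end{lemma}

\begin{proof}
Let $Z$ be the supremum, which is finite by Gronwall's inequality, and let $Z_0$ be the quantity in parentheses. The resets do not affect $Q\zeta$, so Duhamel's formula from time $0$ gives $\|Q\zeta\|\le Z_0+TbZ/\kappa$. Duhamel's formula from the preceding node gives $\|P\zeta\|\le Z_0+bZ/(4b)$. Adding these, $Z\le2Z_0+Z/2$.
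\end{proof}

\begin{lemma}\label{lem:dependence}
Suppose that the pinned solution $z$ of $(y,z_0)$ is bounded by $3\Lambda$, and that
\[
 \delta=\|z_0'-z_0\|_s+\max_m\|y_m'-y_m\|_s\le1.
\]
Then the pinned solution $z'$ of $(y',z_0')$ is bounded by $4\Lambda$, and $\|z'-z\|_s\le4\delta$.

Wherever the pinned solution is bounded by $4\Lambda$, the derivatives of $z(t)\in X^s$ and of $F$ with respect to $(y,z_0)$, of orders $1$ to $n_0$, are bounded by $\Lambda^C$.
\end{lemma}

\begin{proof}
As long as $\|z'\|_s\le5\Lambda$, the difference $z'-z$ satisfies~\eqref{eq:linear}, with $\rho=0$ and with $q$ an average of $f'$ between $u$ and $u'$. Lemma~\ref{lem:linear} and continuation give the first assertion.

The pinned solution is a finite composition of local flows and affine maps, so it depends smoothly on $(y,z_0)$. Given directions indexed by $1,\dots,n$, let $\zeta_I$ be its mixed derivative in the directions $i\in I$, and let $w_I$ be the first component of $\zeta_I$. Then $\zeta_I$ satisfies~\eqref{eq:linear} with $q=f'(u)$ and $\rho=-(0,\omega^{-1}e_I)$, where
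\begin{equation}\label{eq:faa}
 e_I=\sum_{\mathcal P}f^{(|\mathcal P|)}(u)\prod_{B\in\mathcal P}w_B.
\end{equation}
The sum is over the partitions $\mathcal P$ of $I$ into at least two blocks. If $|I|\ge2$, then the initial and reset data of $\zeta_I$ vanish. The bounds follow from Lemma~\ref{lem:linear} by induction on~$|I|$.
\end{proof}

\begin{lemma}\label{lem:numerical}
Suppose that the nodes are multiples of $h$, that $h\le\Lambda^{-C}$, and that the pinned solution of $(y,z_0)$ is bounded by $4\Lambda$. Then the numerical pinned solution differs from it by at most $\Lambda^Ch^r$ in $X^{s_0}$, and
\[
 |F^h-F|+\|\partial_{z_0}F^h-\partial_{z_0}F\|_{X^s\to Y}\le\Lambda^Ch^r
 \qquad\text{at }(y,z_0).
\]
\end{lemma}

\begin{proof}
Let $e_j$ be the difference of the two pinned solutions at time $jh$, and let $e_j^-$ be its value before any reset. Thus $e_j=Qe_j^-$ at the nodes $t_m$, $m\ge1$, and $e_j=e_j^-$ otherwise. As long as $\|e_j\|_{s_0}\le1$, Definition~\ref{def:disc} gives
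\[
 e_{j+1}^-=U_he_j+hq_j+\rho_j,\qquad
 \|q_j\|_{s_0+1}\le b\|e_j\|_{s_0},\qquad\|\rho_j\|_{s_0}\le\Lambda^Ch^{r+1}.
\]
Let $Z_j=\max_{i\le j}\|e_i^-\|_{s_0}$, so that $Z_0\le\Lambda^Ch^r$. Sum the $Q$ component from time $0$ and the $P$ component from the preceding node, as in Lemma~\ref{lem:linear}. This gives $Z_{j+1}\le\Lambda^Ch^r+Z_j/2$. By induction, $Z_j\le2\Lambda^Ch^r\le1$ for all~$j$.

Now differentiate both pinned solutions in a unit direction of $X^s$. The exact derivative $\zeta$ has $\|\zeta\|_s\le4$, by Lemma~\ref{lem:linear}. The difference of the two derivatives satisfies a recursion of the same form, except that $\rho_j$ has the additional term
\[
 h\bigl(DN_h(z(jh)+e_j)-DN_h(z(jh))\bigr)\zeta(jh).
\]
This term is at most $\Lambda^Ch^{r+1}$, so the same estimate results. The mismatches are the $P$ components before the resets, less the common vector~$y$, and the lemma follows.
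\end{proof}

\section{Control of the low modes}\label{sec:control}

Given a pinned solution bounded by $4\Lambda$, and a force $e(t,x)$, solve~\eqref{eq:linear} with $q=f'(u)$, with $\rho=-(0,\omega^{-1}e)$, and with zero initial and reset data. Define the \emph{response}
\[
 \kL e=\bigl(P\zeta(t_m-)\bigr)_{1\le m\le\bar m}.
\]
By Lemma~\ref{lem:linear},
\begin{equation}\label{eq:L}
 |\kL e|\le\Lambda^C\|e\|_{L^2((0,T)\times\TT^d)}.
\end{equation}
We extend $\kL$, the derivatives of $F$, and the inner product of $Y$ to complex arguments by complex multilinearity. The first step is to show that every component of the response can be excited by one of a short list of forces.

\begin{lemma}\label{lem:target}
For each unit vector $\phi\in Y$ there are $n\in\{3,\dots,n_0\}$, $\tau\in\RR$ and $\xi\in\ZZ^d$, with $\tau\ge\xi_1$ and $|\tau|+|\xi|\le\Lambda^C$, such that
\[
 \bigl|\phi\cdot\kL\bigl(f^{(n)}(u)\,e^{\ii(\xi\cdot x-\tau t)}\bigr)\bigr|\ge\Lambda^{-C}.
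\]
\end{lemma}

\begin{proof}
On $[t_{m-1},t_m)$, let $w$ be the cubic polynomial in $t$, with low frequency coefficients, for which $\zeta=(w,\omega^{-1}w_t)$ is $0$ at $t_{m-1}$ and tends to $\phi_m$ at $t_m$. Put
\[
 e=-\bigl(w_{tt}+\omega^2w+f'(u)w\bigr).
\]
Then $\kL e=\phi$. Since $s-1>d/2$, both $u$ and $e$ have Lipschitz norm at most $\Lambda^C$ on each slab $(t_{m-1},t_m)\times\TT^d$.

Let $\chi(t)=\min\bigl(1,\delta^{-1}\min_m|t-t_m|\bigr)$. By~\eqref{eq:L}, $|\kL((1-\chi)e)|\le\Lambda^C\delta^{1/2}$. So $\phi\cdot\kL(\chi e)\ge3/4$ for a suitable $\delta=\Lambda^{-C}$. Write
\[
 \chi e=\sum_{n=3}^{n_0}f^{(n)}(u)\,e_n,\qquad
 e_n=\frac{\chi e\,f^{(n)}(u)}{\sum_{j=3}^{n_0}f^{(j)}(u)^2}.
\]
The $e_n$ vanish at the nodes. By~\eqref{eq:f}, they have Lipschitz norm at most $\Lambda^C$ on $(\RR/T\ZZ)\times\TT^d$. Truncating their space-time Fourier series at $|\tau|+|\xi|\le W$ therefore makes an $L^2$ error at most $\Lambda^C/W$. For a suitable $W=\Lambda^C$, this changes $\phi\cdot\kL(\chi e)$ by at most $1/4$.

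There remain at most $\Lambda^C$ terms, each with a coefficient at most $\Lambda^C$, and one of them must give the required lower bound. Replacing $(\tau,\xi)$ by $(-\tau,-\xi)$ conjugates the expression, so we can arrange that $\tau\ge\xi_1$.
\end{proof}

These forces will be produced by waves of frequency about $K$, where
\[
 K=\lceil\Lambda^{C_1}\rceil
\]
and $C_1$ is sufficiently large. \emph{Until $C_1$ is fixed, in the proof of Theorem~\ref{thm:control}, the constants $C$ do not depend on it.} Put $\theta_k=k\cdot x-\omega_kt$. Let $E_k^\pm$ be the initial state of the complex free solution whose first component is $e^{\pm\ii\theta_k}$.

\begin{lemma}\label{lem:interaction}
Let $3\le n\le n_0$. Given $k_1,\dots,k_n\in\ZZ^d$ and signs $\varsigma_1,\dots,\varsigma_n$, put $k_I=\sum_{i\in I}\varsigma_ik_i$. Suppose that $|k_I|\ge K/2$ for every nonempty proper subset $I$ of $\{1,\dots,n\}$. Then, at any pinned solution bounded by $4\Lambda$,
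\[
 \partial_{z_0}^nF\,(E_{k_1}^{\varsigma_1},\dots,E_{k_n}^{\varsigma_n})
 =\kL\Bigl(f^{(n)}(u)\,e^{\ii\sum_i\varsigma_i\theta_{k_i}}\Bigr)+O(\Lambda^C/K).
\]
If also $|\sum_{i=1}^n\varsigma_ik_i|\ge K/2$, then the left side is $O(\Lambda^C/K)$.
\end{lemma}

\begin{proof}
Use the notation of~\eqref{eq:faa}. We have $[f^{(j)}(u)]_0\le\Lambda^C$ and $[E_k^\pm]_{\pm k}=\sqrt2$. Induction on $|I|$, using~\eqref{eq:norms} and Lemma~\ref{lem:linear} for the norm $[\,\cdot\,]_{k_I}$, gives
\[
 [e_I]_{k_I}+[\zeta_I]_{k_I}\le\Lambda^C\qquad\text{for all nonempty }I.
\]
If $|I|\ge2$ and $|k_I|\ge K/2$, then $[\omega^{-1}e_I]\le\Lambda^C/K$ by~\eqref{eq:norms}. Lemma~\ref{lem:linear} for the norm $[\,\cdot\,]$ then gives
\begin{equation}\label{eq:small}
 [\zeta_I]\le\Lambda^C/K.
\end{equation}
In particular this proves the last assertion.

The free solution from $E_{k_i}^{\varsigma_i}$ is unaffected by the resets, because $K/2>\kappa$. Its difference from $\zeta_{\{i\}}$ therefore satisfies~\eqref{eq:linear} with zero data and with the force $f'(u)e^{\ii\varsigma_i\theta_{k_i}}$. The argument just given yields
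\[
 [w_{\{i\}}-e^{\ii\varsigma_i\theta_{k_i}}]\le\Lambda^C/K.
\]
The derivative to be computed is $\kL e_{\{1,\dots,n\}}$. In~\eqref{eq:faa}, the partition into singletons gives the main term, up to an error $\Lambda^C/K$. Every other partition has a block to which~\eqref{eq:small} applies. Now use~\eqref{eq:L}.
\end{proof}

We need many groups of waves that produce the same force and do not interfere with each other. They are separated by a convexity device like that of Behrend~\cite{Behrend}. This is where $d\ge2$ and $n\ge3$ are used.

\begin{lemma}\label{lem:waves}
Let $n,\tau,\xi$ be as in Lemma~\ref{lem:target}, and let $R\le\Lambda^C$ be a positive integer. There are distinct $k_{i,j}\in\ZZ^d$, for $1\le i\le n$ and $1\le j\le R$, such that $K\le|k_{i,j}|\le\Lambda^CK$ and:
\begin{enumerate}
\item for each $j$,
\[
 \sum_{i<n}\theta_{k_{i,j}}-\theta_{k_{n,j}}=\xi\cdot x-\tau_jt,\qquad
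 |\tau_j-\tau|\le\Lambda^CK^{-1/2};
\]
\item every sum $\sum_{i\in I}\varsigma_ik_{i,j_i}$ with $I\ne\emptyset$ has length at least $K/2$, unless $I=\{1,\dots,n\}$, the signs are $\pm(+,\dots,+,-)$, and $j_1=\dots=j_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_j=j+nRj^2$ and $c_*=2nc_R$, and define
\[
 a_{i,j}=K(2^{i-1}c_*+c_j)\quad(i<n),\qquad a_{n,j}=\sum_{i<n}a_{i,j}.
\]
These are distinct multiples of $K$. Suppose that $\sum_{i\in I}\varsigma_ia_{i,j_i}=0$ with $I\ne\emptyset$. The terms in the $c_j$ total less than $c_*$ in absolute value, so the corresponding signed sum of the numbers $1,2,\dots,2^{n-2},2^{n-1}-1$ vanishes. This forces $I=\{1,\dots,n\}$, and the signs to be $\pm(+,\dots,+,-)$. Then $\sum_{i<n}c_{j_i}=(n-1)c_{j_n}$, and so
\[
 \sum_{i<n}j_i=(n-1)j_n,\qquad\sum_{i<n}j_i^2=(n-1)j_n^2.
\]
Hence all the $j_i$ are equal.

Fix $j$ and omit it from the notation. With $\mathbf e_1,\mathbf e_2$ the first two coordinate vectors, set
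\begin{gather*}
 k_1=a_1\mathbf e_1+\beta\mathbf e_2,\qquad k_2=a_2\mathbf e_1-\beta\mathbf e_2,\\
 k_i=a_i\mathbf e_1\quad(2<i<n),\qquad k_n=a_n\mathbf e_1-\xi.
\end{gather*}
For any $\beta$, distinctness and Item~2 follow from the first coordinates, because $|\xi|\le K/2$. Also $\sum_{i<n}k_i-k_n=\xi$.

The function $\Omega(\beta)=\sum_{i<n}\omega_{k_i}-\omega_{k_n}$ increases to infinity on $\beta\ge0$, and
\[
 \Omega(0)=\xi_1+O(\Lambda^C/K),\qquad \Omega'(\beta)\le2\beta/K.
\]
Let $\beta$ be the least nonnegative integer with $\Omega(\beta)\ge\tau$. If $\beta=0$, then $\xi_1\le\tau\le\Omega(0)$, and Item~1 holds. Otherwise $\Omega(\beta-1)<\tau$, so
\[
 \sqrt{1+a_1^2+(\beta-1)^2}-\sqrt{1+a_1^2}<\tau-\Omega(0)\le\Lambda^C.
\]
Thus $\beta\le\Lambda^CK^{1/2}$, and $0\le\Omega(\beta)-\tau\le2\beta/K\le\Lambda^CK^{-1/2}$.
\end{proof}

The \emph{controls} $g\in\RR^D$ are the real and imaginary parts of those $g_k$ for which $K\le|k|\le K^2$. When the other coefficients of $z_0$ are held fixed, we write $F(y,g)$ for $F(y,z_0)$. The affine map $g\mapsto z_0\in X^s$ has Lipschitz constant at most~$1$.

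Theorem~\ref{thm:control} is the main estimate. It is important that one exceptional set serves for all $y$, because $y$ will later depend on~$z_0$.

\begin{theorem}\label{thm:control}
There are constants $C_1,C_2$, and an open set $\kB\subseteq X^s$ with $\mu(\kB)\le e^{-\Lambda}$, such that the following holds for all $z_0\notin\kB$. The controls satisfy $|g|_\infty\le\Lambda$, and, for every $y$ whose pinned solution has $\sup_t\|z(t)\|_s<2\Lambda$,
\begin{equation}\label{eq:control}
 |\nabla_g(\phi\cdot F)(y,g)|\ge\Lambda^{-C_2}|\phi|\qquad\text{for all }\phi\in Y.
\end{equation}
\end{theorem}

\begin{proof}
Let $\kB$ be the set where the conclusion fails. It is open, by continuous dependence. We estimate its probability conditionally on all the coefficients other than the controls.

Let $z^\flat$ be the initial state with $g=0$, and put $\alpha=\min(\frac12,p-s-\frac d2)>0$. On the cube $|g|_\infty\le\Lambda$,
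\begin{equation}\label{eq:cube}
 \|z_0-z^\flat\|_s\le C\Lambda K^{-\alpha}\le\tfrac12.
\end{equation}
Call $y$ \emph{admissible} if the pinned solution of $(y,z^\flat)$ is bounded by $3\Lambda$. By Lemma~\ref{lem:dependence}, if $g$ is in the cube, then every $y$ in the statement is admissible. By the same lemma, if $y$ is admissible, $\max_m\|y_m'-y_m\|_s\le\frac12$, and $g$ is in the cube, then the pinned solution of $(y',g)$ is bounded by~$4\Lambda$.

\medskip\noindent\emph{A large mixed derivative.}
Fix an admissible $y$ and a unit vector $\phi$, and put $G(g)=\phi\cdot F(y,g)$. Apply Lemma~\ref{lem:target} to the pinned solution of $(y,z^\flat)$. This gives $n,\tau,\xi$, and a number
\[
 \gamma=\phi\cdot\kL\bigl(f^{(n)}(u)e^{\ii(\xi\cdot x-\tau t)}\bigr),\qquad|\gamma|\ge\Lambda^{-C},
\]
none of which depends on~$g$. Take the $k_{i,j}$ of Lemma~\ref{lem:waves}, with
\[
 R=\lceil\Lambda^2M\rceil.
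\]
They are among the control frequencies, and $\Lambda^{-C}K^{-p}\le\sigma_{k_{i,j}}\le K^{-p}$. Define
\[
 \partial_{i,j}=\frac\partial{\partial\Re g_{k_{i,j}}}\quad(i<n),\qquad
 \partial_{n,j}=\frac\partial{\partial\Re g_{k_{n,j}}}+\ii\frac\partial{\partial\Im g_{k_{n,j}}}.
\]
For the corresponding $k$, these differentiate $z_0$ in the directions $\frac12\sigma_k(E_k^++E_k^-)$ and $\sigma_kE_k^-$, respectively.

Expand $\partial_{1,j_1}\cdots\partial_{n,j_n}G$ in the signs, and apply Lemma~\ref{lem:interaction}. By Item~2 of Lemma~\ref{lem:waves}, a main term occurs only if all the $j_i$ have a common value $j$ and the first $n-1$ signs are positive. In that term, $\tau_j$ can be replaced by $\tau$, with an error $\Lambda^CK^{-1/2}$, by~\eqref{eq:L}.

Also, $u$ and $\kL$ can be replaced by their values at $g=0$, with an error $\Lambda^CK^{-\alpha}$. Indeed, $u$ changes by at most this much in $H^s$, by~\eqref{eq:cube} and Lemma~\ref{lem:dependence}. The resulting change in the coefficient $f'(u)$ of~\eqref{eq:linear} acts as an additional force, to which~\eqref{eq:L} applies. Therefore, throughout the cube,
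\begin{equation}\label{eq:mixed}
 \partial_{1,j_1}\cdots\partial_{n,j_n}G
 =\Bigl(\prod_i\sigma_{k_{i,j_i}}\Bigr)
 \Bigl(2^{1-n}\gamma\,\mathbf 1_{j_1=\dots=j_n}+O(\Lambda^CK^{-\alpha})\Bigr).
\end{equation}

\medskip\noindent\emph{A small gradient is unlikely.}
Put $\eta=K^{-n_0p-1}$, and let $\kE$ be the set of $g$ in the cube for which $|\nabla G(g)|\le\eta$. For each $i<n$, group the variables $\Re g_{k_{i,j}}$, $1\le j\le R$, into a block. Take two independent copies of each block, and one copy of all the other controls. Choosing one copy of each block gives the $2^{n-1}$ vertices of a random box in $\RR^D$. Applying the Cauchy--Schwarz inequality once for each block,
\begin{equation}\label{eq:box}
 \PP(\text{all the vertices are in }\kE)\ge\PP(\kE)^{2^{n-1}}.
\end{equation}

Let $d_{i,j}$ be the difference of the two copies of $\Re g_{k_{i,j}}$. Suppose that all the vertices are in $\kE$. Then the box lies in the cube, and $|d_{i,j}|\le2\Lambda$. For each $j$, the alternating sum of $\partial_{n,j}G$ over the vertices has modulus at most $2^{n-1}\eta$. That sum is also the average over the box of
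\[
 \sum_{j_1,\dots,j_{n-1}}d_{1,j_1}\cdots d_{n-1,j_{n-1}}\;
 \partial_{1,j_1}\cdots\partial_{n-1,j_{n-1}}\partial_{n,j}G.
\]
If $|d_{i,j}|\ge1$ for all $i<n$, then by~\eqref{eq:mixed} its modulus is at least
\[
 K^{-np}\bigl(\Lambda^{-C}-\Lambda^CK^{-\alpha}\bigr).
\]
Here we have used that $R\le\Lambda^C$, independently of $K$. We now fix $C_1$ so large that this exceeds $2^{n-1}\eta$, and that the earlier requirements on $K$ hold. From here on, $C$ may depend on~$C_1$.

It follows that, if all the vertices are in $\kE$, then for every $j$ there is an $i<n$ with $|d_{i,j}|<1$. The $d_{i,j}$ are independent Gaussians of variance $2$, so $\PP(|d_{i,j}|\ge1)>1/3$. By~\eqref{eq:box},
\begin{equation}\label{eq:smallball}
 \PP(\kE)\le(1-3^{-n_0})^{R/2^{n-1}}\le e^{-R/C}.
\end{equation}

\medskip\noindent\emph{All $y$ and $\phi$ at once.}
The admissible $y$ lie in a ball of radius $\Lambda^C$ in $Y$. For $g$ in the cube, Lemma~\ref{lem:dependence} shows that $\nabla_g(\phi\cdot F)$ changes by at most $\eta/2$ when an admissible $y$ and a unit vector $\phi$ are moved by at most $\Lambda^{-C}$. A maximal $\Lambda^{-C}$-separated set of such pairs $(y,\phi)$ has at most $\Lambda^{CM}$ elements. Apply~\eqref{eq:smallball} to each of them. Except with probability
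\[
 2De^{-\Lambda^2/2}+\Lambda^{CM}e^{-\Lambda^2M/C},
\]
$g$ is in the cube, and $|\nabla_g(\phi\cdot F)|\ge\eta/2$ for all admissible $y$ and all unit vectors $\phi$. Since $D\le\Lambda^C$, this probability is at most $e^{-\Lambda}$ for large~$\Lambda$. Choose $C_2$ so that $\Lambda^{-C_2}\le\eta/2$.
\end{proof}

\section{Shadowing}\label{sec:shadowing}

Hold fixed the coefficients of $z_0$ other than the controls. Let $\kU$ be the open set of $(y,g)$ at which $\sup_t\|z(t)\|_s<2\Lambda$ and the least singular value of $\partial_gF\colon\RR^D\to Y$ exceeds $\frac12\Lambda^{-C_2}$. On $\kU$, the derivative $\partial_gF$ has the smooth right inverse
\[
 E=(\partial_gF)^{\mathsf T}\bigl(\partial_gF\,(\partial_gF)^{\mathsf T}\bigr)^{-1}.
\]
By Lemma~\ref{lem:dependence}, for $\psi\in Y$ with $|\psi|\le\Lambda^{-C}$,
\begin{equation}\label{eq:E}
 \|E\|+\|\partial_gE\|\le\Lambda^C,\qquad
 \|\partial_gF(y,g+E\psi)E-1\|\le\Lambda^C|\psi|.
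\end{equation}
The first consequence concerns arbitrary perturbations of the equation.

\begin{theorem}\label{thm:shadow}
There is a constant $A$ such that, for $\mu$-almost every $z_0$, the following holds for all sufficiently large integers $\Lambda$ and all integers $1\le T\le\Lambda$. Suppose that $\tilde z\in C([0,T];X^s)$ satisfies $\tilde z(0)=z_0$, $\|\tilde z(t)\|_s\le\Lambda$, and
\[
 \frac{d\tilde z}{dt}=J\omega\tilde z+\kN(\tilde z)+\rho,\qquad
 \delta=\int_0^T\|\rho\|_s\,dt\le\Lambda^{-A}.
\]
Then there is a solution $z$ of~\eqref{eq:system} with $\sup_{0\le t\le T}\|z(t)-\tilde z(t)\|_s\le\Lambda^A\delta$.
\end{theorem}

\begin{proof}
Choose nodes for each pair $(\Lambda,T)$. Since $\sum_\Lambda\Lambda e^{-\Lambda}<\infty$, almost every $z_0$ lies in only finitely many of the sets $\kB$ of Theorem~\ref{thm:control}. So assume that $z_0\notin\kB$, and put $y_m=P\tilde z(t_m)$.

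By Lemma~\ref{lem:linear} and continuation, the pinned solution of $(y,z_0)$ is within $4\delta$ of $\tilde z$. Thus $(y,g)\in\kU$ and $|F(y,g)|\le\Lambda^C\delta$. By~\eqref{eq:E}, the map $\psi\mapsto\psi-F(y,g+E\psi)$ is a contraction of a ball of radius $\Lambda^{-C}$, and its fixed point has $|\psi|\le\Lambda^C\delta$. The pinned solution of $(y,g+E\psi)$ has no mismatch, so it is a true solution. Lemma~\ref{lem:dependence} gives the estimate.
\end{proof}

For statistics we must also know the distribution of the shadowing solutions. Write $z(t;z_0)$ for the solution of~\eqref{eq:system} from $z_0$. Let $\pi$ be the $\mu$-probability that this solution fails to exist on $[0,T]$ with $\sup_t\|z(t;z_0)\|_s\le\Lambda$. No bound on the numerical solution is assumed.

\begin{theorem}\label{thm:main}
Let $d\ge2$, let $f$ satisfy~\eqref{eq:f}, and let a discretization of order~$r$ be given. There is a constant $A$ such that the following holds whenever $\Lambda\ge A$, \eqref{eq:range} holds, and $T$ is a multiple of~$h$. Put
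\[
 \delta=\Lambda^Ah^r+e^{-\Lambda}+\pi.
\]
There are a Borel set $\Omega\subseteq X^s$ with $\mu(\Omega)\ge1-\delta$, and a Borel map $\Sigma\colon X^s\to X^s$, such that:
\begin{enumerate}
\item if $z_0\in\Omega$, then the numerical solution from $z_0$ satisfies
\[
 \max_{0\le jh\le T}\|z_j^h-z(jh;\Sigma z_0)\|_{s_0}\le\Lambda^Ah^r;
\]
\item $|\mu(\Sigma^{-1}B)-\mu(B)|\le\delta$ for every Borel set $B\subseteq X^s$.
\end{enumerate}
\end{theorem}

\begin{proof}
There is nothing to prove if $\Lambda^Ah^r\ge1$. So we may assume that $h$ is less than any required negative power of $\Lambda$, and choose the nodes to be multiples of~$h$. Let $\kG$ be the Borel set of those $z_0\notin\kB$ whose solution exists on $[0,T]$ and is bounded by $\Lambda$. Then $\mu(\kG)\ge1-e^{-\Lambda}-\pi$. We will construct the inverse of $\Sigma$ on $\kG$, by changing only the controls.

\medskip\noindent\emph{Matching the mismatches.}
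For $(y,g)\in\kU$, consider the equation
\begin{equation}\label{eq:match}
 F^h(y,g+E\psi)=F(y,g)
\end{equation}
for $\psi$ in a ball of fixed radius $\Lambda^{-C}$. By~\eqref{eq:E} and Lemma~\ref{lem:numerical}, the $\psi$-derivative of the left side is within $1/2$ of the identity. At $\psi=0$, the two sides differ by at most $\Lambda^Ch^r$. So there is a unique solution $\psi(y,g)$ in the ball, it is $C^1$, and $|\psi|\le\Lambda^Ch^r$.

Put $\Psi(y,g)=g+E\psi$. Differentiating~\eqref{eq:match} in $g$, with $y$ fixed, gives
\[
 \partial_gF^h(y,\Psi)\,E\,\partial_g\psi
 =\partial_gF(y,g)-\partial_gF^h(y,\Psi)\bigl(1+(\partial_gE)\psi\bigr).
\]
The right side is $O(\Lambda^Ch^r)$, by Lemmas~\ref{lem:dependence} and~\ref{lem:numerical}. Hence
\begin{equation}\label{eq:Psi}
 |\Psi-g|+\|\partial_g\Psi-1\|\le\Lambda^Ch^r\qquad\text{on }\kU.
\end{equation}

For an initial state with controls $g$, put $y(g)=\bigl(Pz(t_m;z_0)\bigr)_m$, so that $F(y(g),g)=0$. If the state is in $\kG$, then Theorem~\ref{thm:control} and Lemma~\ref{lem:dependence} show that
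\begin{equation}\label{eq:ball}
 (y(g),g')\in\kU\qquad\text{whenever }|g'-g|\le\Lambda^{-C}.
\end{equation}
Define $S(g)=\Psi(y(g),g)$, which is $C^1$ near such $g$.

By~\eqref{eq:match}, $F^h(y(g),S(g))=0$. The numerical pinned solution of $(y(g),S(g))$ is therefore the numerical solution from $S(g)$. By Lemma~\ref{lem:numerical}, it is within $\Lambda^Ch^r$ of the exact pinned solution of $(y(g),S(g))$. By Lemma~\ref{lem:dependence}, that in turn is within $\Lambda^Ch^r$ of the pinned solution of $(y(g),g)$, which is the exact solution from $g$. Thus
\begin{equation}\label{eq:close}
 \max_{0\le jh\le T}\|z_j^h(S(g))-z(jh;g)\|_{s_0}\le\Lambda^Ch^r.
\end{equation}

\medskip\noindent\emph{Injectivity.}
Suppose that $g$ and $g'$ give states in $\kG$, and that $S(g)=S(g')$. Remark~\ref{rem:triangular}, applied to $F^h$, gives $y(g)=y(g')$; call this $y$. Then $\Psi(y,g)=\Psi(y,g')$, so $|g-g'|\le\Lambda^Ch^r$ by~\eqref{eq:Psi}. Thus $g'$ is in the ball of~\eqref{eq:ball}. On that ball $\Psi(y,\cdot)$ is injective, by~\eqref{eq:Psi}. Hence $g=g'$.

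\medskip\noindent\emph{The Jacobian.}
Define
\[
 \Theta(y,g)=\bigl(F(y,g),g\bigr),\quad
 \Theta^h(y,g)=\bigl(F^h(y,g),g\bigr),\quad
 \Xi(y,g)=\bigl(y,\Psi(y,g)\bigr).
\]
By Remark~\ref{rem:triangular}, $\Theta$ and $\Theta^h$ are local diffeomorphisms, both with Jacobian determinant $(-1)^M$. So the locally defined map $\Theta^h\circ\Xi\circ\Theta^{-1}$ has Jacobian determinant $\det\partial_g\Psi$. By~\eqref{eq:match}, this map preserves the first coordinate. Where that coordinate is zero, it is $(0,g)\mapsto(0,S(g))$. Consequently
\begin{equation}\label{eq:det}
 \det DS(g)=\det\partial_g\Psi(y(g),g)=1+O(\Lambda^Ch^r),
\end{equation}
where we have used~\eqref{eq:Psi} and $D\le\Lambda^C$.

\medskip\noindent\emph{The distribution.}
On $\kG$ we have $|g|\le\Lambda^C$. So the standard Gaussian densities at $S(g)$ and at $g$ have the ratio $1+O(\Lambda^Ch^r)$. Regard $S$ as a map $\kG\to X^s$ that leaves the other coefficients unchanged. It is continuous and injective, so it maps Borel sets to Borel sets and has a Borel inverse. Changing variables in $\RR^D$, and then integrating over the other coefficients, gives
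\[
 \mu(S(B))\ge(1-\Lambda^Ch^r)\,\mu(B)\qquad\text{for all Borel }B\subseteq\kG.
\]
Let $\Omega=S(\kG)$. Let $\Sigma$ be $S^{-1}$ on $\Omega$, and the identity elsewhere. For $A$ large, $\mu(\Omega)\ge1-\delta$, and Item~1 is~\eqref{eq:close}. For any Borel set $B$,
\[
 \mu(\Sigma^{-1}B)\ge\mu\bigl(S(B\cap\kG)\bigr)\ge\mu(B)-\delta.
\]
Applying this also to the complement of $B$ gives Item~2.
\end{proof}

\begin{remark}
The derivative of $y(g)$, and hence the norm of $DS$, may be exponentially large in $T$. Neither is estimated in the proof. Only the determinant of $DS$ is needed, and by~\eqref{eq:det} it does not involve that derivative.\qed
\end{remark}

\section{Order}\label{sec:examples}

It remains to verify Definition~\ref{def:disc} for specific integrators, and to estimate~$\pi$ for specific equations. Both steps use standard arguments.

Take a grid with an odd number of points in each direction and spacing $\ell$, and let $h=\nu\ell$ with $\nu$ fixed. Identify grid functions with trigonometric polynomials. Let $\Pi$ be the Fourier projection onto these, and let $\kI$ be interpolation. For integers $j>d/2$ and $i\ge0$, the operator $\kI$ is bounded on $H^j$ uniformly in $\ell$, and
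\[
 \|(1-\kI)w\|_{H^j}+\|(1-\Pi)w\|_{H^j}\le Ch^i\|w\|_{H^{j+i}}.
\]

A \emph{splitting method} for~\eqref{eq:system} is a composition of free flows $U(a_ih)$ and kicks $z\mapsto z+b_ih\kN(z)$, with fixed real coefficients $a_i,b_i$. There are such methods of every order~\cite{HLW}. The \emph{collocation version} uses $U(a_ih)\Pi$ and $\kN_h(z)=(0,-\omega^{-1}\kI f(\Pi u))$ instead, and starts by interpolating $u$ and $u_t$.

\begin{proposition}\label{prp:schemes}
\leavevmode
\begin{enumerate}
\item The collocation version of a splitting method of order $r$ is a discretization of order~$r$, for $s\ge s_0+r+1$.
\item If $\nu<1/\sqrt d$, then for small $h$ the leapfrog scheme~\eqref{eq:leapfrog} is a discretization of order~$2$, for $s\ge s_0+3$.
\end{enumerate}
\end{proposition}

\begin{proof}
For Item~1, let $U_h$ be the product of the linear factors. Then $N_h$ is a fixed linear combination of values of $\kN_h$ at the intermediate stages, each followed by a contractive Fourier multiplier. Since $\omega^{-1}$ gains one derivative, the first two conditions of Definition~\ref{def:disc} hold. The estimate on $\iota_h$ follows from the interpolation estimate.

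Before collocation, the splitting method and the exact solution are both $C^{r+1}$ functions of the time step, with values in $X^{s_0}$. Their derivatives are at most $CB^C$, because each time derivative costs at most one space derivative. Their Taylor coefficients are the same expressions in $J\omega$ and $\kN$ as for an ordinary differential equation, and so they agree through order $r$. The local error is therefore at most $CB^Ch^{r+1}$. Collocation changes each factor by at most $CB^Ch^{r+1}$, and each factor has a Lipschitz constant at most $CB^C$ on the relevant ball of $X^{s_0}$. This proves the first local error estimate.

These arguments apply equally to vector valued $u$. The derivative of the method is the same method applied to the system for $(u,w)$ with nonlinearity $(f(u),f'(u)w)$. Normalizing $\sup_t\|\zeta\|_s=1$ gives the second local error estimate.

For Item~2, define on the grid frequencies
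\[
 \lambda_k^2=1+\frac4{\ell^2}\sum_{i=1}^d\sin^2\frac{k_i\ell}2,\qquad
 \sin\frac{\vartheta_k}2=\frac{h\lambda_k}2,\qquad
 \tilde\omega_k=\frac{\sin\vartheta_k}h.
\]
Since $h^2\lambda_k^2/4\le d\nu^2+h^2/4$, which is bounded away from $1$, we can take $\vartheta_k\in(0,\pi)$. Then $\tilde\omega_k$ is comparable to $\omega_k$, and
\begin{equation}\label{eq:symbols}
 |\vartheta_k-h\omega_k|\le Ch^3\omega_k^3,\qquad
 |\tilde\omega_k^{-1}-\omega_k^{-1}|\le Ch^2\omega_k.
\end{equation}
Let $v$ be $\tilde\omega^{-1}$ applied to the Verlet velocity. In the variables $(u,v)$, the scheme for $f=0$ rotates the $k$th mode through the angle $\vartheta_k$. Let $U_h$ be this rotation, extended by zero on the other frequencies.

One step of~\eqref{eq:leapfrog} is a half kick, then $U_h$, then a half kick, where now
\[
 \kN_h(z)=\bigl(0,-\tilde\omega^{-1}\kI f(\Pi u)\bigr),\qquad
 \iota_h(u,v)=(\kI u,\tilde\omega^{-1}\kI\omega v).
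\]
By~\eqref{eq:symbols}, each factor differs by at most $CB^Ch^3$ from the corresponding factor of the Strang splitting, which has order~$2$. Also $\|\iota_hz-z\|_{s_0}\le Ch^2\|z\|_s$. The rest of the proof is as for Item~1.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $d=2$ or $3$, and let~\eqref{eq:wave} be one of
\begin{equation}\label{eq:examples}
 u_{tt}-\Delta u+\sin u=0,\qquad u_{tt}-\Delta u+cu+u^3=0\quad(c\in\RR).
\end{equation}
Then solutions with data in $X^s$ are global, and
\[
 \sup_{0\le t\le T}\|z(t)\|_s\le C(1+T+\|z_0\|_s)^C.
\]
\end{lemma}

\begin{proof}
We may take $d=3$, since functions on $\TT^2$ are functions on $\TT^3$. Write $B$ for any quantity bounded by $C(1+T+\|z_0\|_s)^C$. Conservation of energy gives $\|z(t)\|_1\le B$; for the sine-Gordon equation, the $L^2$ norm of $u$ is bounded by integrating $u_t$. Duhamel's formula gives
\begin{equation}\label{eq:step}
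 \|z(t)\|_{j+1}\le\|z_0\|_{j+1}+\int_0^t\|f(u)\|_{H^j}\,dt'.
\end{equation}
For the sine-Gordon equation, $\|f(u)\|_{H^1}\le C\|u\|_{H^1}$, so $\|z(t)\|_2\le B$.

For the cubic equation, use the Strichartz estimate
\[
 \|u\|_{L^4_tL^{12}_x}\le C\bigl(\|z(t_0)\|_1+\|u_{tt}-\Delta u\|_{L^1_tL^2_x}\bigr)
\]
on intervals $[t_0,t_0+1]$. This holds on $\RR^3$~\cite{Sogge}, and hence on $\TT^3$ by finite propagation speed. Since $H^1\subset L^6$, it gives $\|u\|_{L^4_tL^{12}_x}\le B$. Now
\[
 \|u^2\nabla u\|_{L^2}\le\|u\|_{L^{12}}^2\|\nabla u\|_{L^3}
 \le C\|u\|_{L^{12}}^2\|z\|_1^{1/2}\|z\|_2^{1/2}.
\]
By~\eqref{eq:step}, $Z=\sup_t\|z(t)\|_2$ satisfies $Z\le B(1+Z^{1/2})$. So $Z\le B$ in this case also.

For $j\ge2$, $\|f(u)\|_{H^j}$ is bounded by a polynomial in $\|u\|_{H^j}$. Induction in~\eqref{eq:step} gives the estimate, and global existence follows.
\end{proof}

We can now prove~\eqref{eq:intro}. Call a real function $\kO$ of a sequence $(z_j)_{0\le jh\le T}$ an \emph{observable} if $|\kO|\le1$ and $\kO$ is $1$-Lipschitz for the norm $\max_j\|z_j\|_{s_0}$.

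\begin{theorem}\label{thm:order}
Let $d=2$ or $3$. Consider either of the equations~\eqref{eq:examples}, with any discretization of order~$r$, for example the leapfrog scheme with $r=2$. Let $z_*\in X^s$ be arbitrary. There are constants $C$ and $A$ such that, for all $h$, all $T\ge1$ and all $0<\eps\le1$, the following hold with
\[
 \delta=C\,h^r\Bigl(T+\frac1\eps+\log\frac1h\Bigr)^A.
\]
\begin{enumerate}
\item There is a Borel map $\Sigma$, with $\Sigma_*\mu$ within $\delta$ of $\mu$ in total variation, such that
\[
 \mu\Bigl(\max_{0\le jh\le T}\|z_j^h-z(jh;\Sigma z_0)\|_{s_0}>\delta\Bigr)\le\delta.
\]
\item For every observable $\kO$,
\[
 \Bigl|\EE_\mu\,\kO\bigl((z^h_j)_j\bigr)-\EE_\mu\,\kO\bigl((z(jh;z_0))_j\bigr)\Bigr|\le5\delta.
\]
\end{enumerate}
Here $C$ may depend on $\|z_*\|_s$. In particular, for each $\beta>0$ there is a $c_0>0$ such that $\delta=O(h^{r-\beta})$, uniformly for $T\le h^{-c_0}$ and $\eps\ge h^{c_0}$.
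\end{theorem}

\begin{proof}
Increase $T$ to the next multiple of $h$. By the Gaussian tail bound for norms,
\[
 \|z_0\|_s\le\|z_*\|_s+C\bigl(1+\log(1/h)\bigr)
\]
except with probability $h^r$. By Lemma~\ref{lem:growth}, we can therefore choose
\[
 \Lambda=C\bigl(T+\eps^{-1}+\log(1/h)\bigr)^C
\]
so that~\eqref{eq:range} holds, $\pi\le h^r$, and $e^{-\Lambda}\le h^r$. Item~1 is then Theorem~\ref{thm:main}.

For Item~2, replacing the numerical solution from $z_0$ by the exact solution from $\Sigma z_0$ changes the expectation by at most $3\delta$. Replacing $\Sigma_*\mu$ by $\mu$ changes it by at most $2\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFS} W. Bao, Y. Feng, and C. Su.
Uniform error bounds of a time-splitting spectral method for the long-time dynamics of the nonlinear Klein--Gordon equation with weak nonlinearity.
arXiv:2001.10868.

\bibitem{BFY} W. Bao, Y. Feng, and W. Yi.
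Long time error analysis of finite difference time domain methods for the nonlinear Klein--Gordon equation with weak nonlinearity.
arXiv:1903.01133.

\bibitem{Behrend} F. A. Behrend.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Nat. Acad. Sci. USA} 32, 1946.

\bibitem{CCW} A. Carbery, M. Christ, and J. Wright.
Multidimensional van der Corput and sublevel set estimates.
\emph{J. Amer. Math. Soc.} 12, 1999.

\bibitem{CW} N. Chandramoorthy and Q. Wang.
On the probability of finding a nonphysical solution through shadowing.
arXiv:2010.13768.

\bibitem{CHL} D. Cohen, E. Hairer, and C. Lubich.
Conservation of energy, momentum and actions in numerical discretizations of non-linear wave equations.
\emph{Numer. Math.} 110, 2008.

\bibitem{EH} J.-P. Eckmann and M. Hairer.
Uniqueness of the invariant measure for a stochastic PDE driven by degenerate noise.
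\emph{Comm. Math. Phys.} 219, 2001.

\bibitem{FP} C. Foias and G. Prodi.
Sur le comportement global des solutions non-stationnaires des \'equations de Navier--Stokes en dimension~2.
\emph{Rend. Sem. Mat. Univ. Padova} 39, 1967.

\bibitem{HLW} E. Hairer, C. Lubich, and G. Wanner.
\emph{Geometric Numerical Integration}.
Second edition, Springer, 2006.

\bibitem{HM} M. Hairer and J. C. Mattingly.
Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing.
\emph{Ann. of Math.} 164, 2006.

\bibitem{HYG} S. M. Hammel, J. A. Yorke, and C. Grebogi.
Numerical orbits of chaotic processes represent true orbits.
\emph{Bull. Amer. Math. Soc.} 19, 1988.

\bibitem{KLU} Y. Kurylev, M. Lassas, and G. Uhlmann.
Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations.
\emph{Invent. Math.} 212, 2018.

\bibitem{MPS} J. E. Marsden, G. W. Patrick, and S. Shkoller.
Multisymplectic geometry, variational integrators, and nonlinear PDEs.
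\emph{Comm. Math. Phys.} 199, 1998.

\bibitem{MW} J. E. Marsden and M. West.
Discrete mechanics and variational integrators.
\emph{Acta Numer.} 10, 2001.

\bibitem{PC} G. W. Patrick and C. Cuell.
Error analysis of variational integrators of unconstrained Lagrangian systems.
\emph{Numer. Math.} 113, 2009.

\bibitem{Reich} S. Reich.
Backward error analysis for numerical integrators.
\emph{SIAM J. Numer. Anal.} 36, 1999.

\bibitem{Sogge} C. D. Sogge.
\emph{Lectures on Non-Linear Wave Equations}.
Second edition, International Press, 2008.

\bibitem{Tupper1} P. F. Tupper.
A conjecture about molecular dynamics.
arXiv:math/0610124.

\bibitem{Tupper2} P. F. Tupper.
The relation between approximation in distribution and shadowing in molecular dynamics.
\emph{SIAM J. Appl. Dyn. Syst.} 8, 2009. arXiv:0805.3999.

\end{thebibliography}

\end{document}
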